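\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bE{{\mathbb E}}
\newcommand\bT{{\mathbb T}}
\newcommand\bB{{\mathbb B}}
\newcommand\CS{{\mathcal S}}
\newcommand\fg{{\mathfrak g}}
\newcommand\la{\lambda}
\newcommand\al{\alpha}
\newcommand\om{\omega}
\newcommand\ep{\epsilon}
\newcommand\Var{\operatorname{Var}}
\newcommand\End{\operatorname{End}}
\newcommand\ch{\operatorname{ch}}

\begin{document}
\title[Dirac eigenvalues of compact simple Lie groups]{Dirac eigenvalues of compact simple Lie groups: An extremality theorem}
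\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the simply connected compact simple Lie groups whose bi-invariant metric has the largest first Dirac eigenvalue among all metrics that dominate it. They are $SU(2)$, $Spin(4k)$, $E_7$ and $E_8$. Thus the sharp Vafa--Witten estimate holds for some groups of higher rank and fails for others, including $SU(3)$. The construction of the counterexamples also shows that every closed spin manifold of dimension at least three carries metrics with arbitrarily many harmonic spinors.
\end{abstract}

\maketitle

\section{Introduction}

Vafa and Witten \cite{VW} discovered that the index theorem bounds the small eigenvalues of a Dirac operator from above. One produces a harmonic spinor for a twisted operator, and then uses it as a test section for the untwisted one. Baum \cite{Bau} made the resulting bound explicit by means of maps to spheres. It is natural to ask on which manifolds there is a sharp bound of this kind.

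We fix some terminology. Let $M$ be a closed spin manifold. For a Riemannian metric $g$ with local orthonormal frame $e_1,\dots,e_n$, the {\bf Dirac operator} is
$$
D_g=\sum_{a=1}^n c(e_a)\nabla_{e_a}.
$$
Write $\la_1(g)$ for the smallest eigenvalue of $D_g^2$.

\begin{definition}
A metric $g_0$ is {\bf Dirac extremal} if $\la_1(g)\le\la_1(g_0)$ for every metric $g\ge g_0$.
\end{definition}

The basic result is the following.

\begin{theorem}[\cite{He}; see also \cite{Ba2}]
The round metric on a sphere is Dirac extremal.
\end{theorem}

Davaux and Min-Oo \cite{DM} obtained a sharp bound for complex projective spaces. Goette \cite{G1} treated symmetric spaces $U/K$ of compact type with $\operatorname{rk}U-\operatorname{rk}K\le1$; see \cite{G2} for a correction in odd dimensions. For larger rank difference the relevant index vanishes, and the question was left open.

\subsection{Extremal groups}
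For a compact group $G=(G\times G)/G$, the rank difference is the rank of $G$. So the results above cover only one simple group, namely $SU(2)$.

\begin{problem}\label{prob}
Let $G$ be a simply connected compact simple Lie group. Is its bi-invariant metric $g_0$ Dirac extremal?
\end{problem}

The answer is governed by a finite set of weights. Let $r$ be the rank, $\Lambda$ the weight lattice, and $\rho$ the half sum of the positive roots. Put
\begin{equation}\label{eq:Xi}
m:=\min\{|\xi|^2:\xi\in\rho+2\Lambda\},\qquad \Xi:=\{\xi\in\rho+2\Lambda:|\xi|^2=m\}.
\end{equation}
We will see that $\Xi$ labels the lowest eigenspinors of $g_0$. The dimension of its span is as follows.
\begin{description}
\item[Types $A_r$, $B_r$, $E_6$, $F_4$, $G_2$] The set $\Xi$ has two elements, and spans a line.
\item[Type $C_r$] The span has dimension $\lceil r/2\rceil$.
\item[Type $D_r$] The span has dimension $(r-1)/2$ for odd $r$, and $r$ for even $r$.
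\item[Types $E_7$, $E_8$] The span has dimension $r$.
\end{description}
It turns out that $g_0$ is extremal exactly when this dimension is $r$. Our first main result solves Problem \ref{prob}.

\begin{theorem}\label{thm:main}
Let $G$ be a simply connected compact simple Lie group.
\begin{itemize}
\item[a)] If $G$ has type $A_1$, $D_{2k}$ $(k\ge2)$, $E_7$ or $E_8$, then $g_0$ is Dirac extremal.
\item[b)] In every other type it is not. More precisely, there is $c>0$ such that each $C^0$-neighborhood of $g_0$ contains a metric $g\ge g_0$ with $\la_1(g)\ge\la_1(g_0)+c$.
\end{itemize}
\end{theorem}

The groups in a) are the simply laced ones whose Weyl group contains $-1$.

Our use of PRV-components parallels the work of Barbasch, Dong and Wong \cite{BDW} on Dirac series of complex groups. They sharpen a norm inequality for the constituents of $\pi\otimes V(\rho)$ to an inequality in the positive root cone. In this form it survives further tensoring, and its extreme case is a single PRV-component of multiplicity one. We use the classical finite-dimensional forms of both facts (Lemma \ref{lem:prv}). The cone inequality gives the operator estimate behind a). Multiplicity one turns the lowest eigenspinors into modules over a Clifford algebra of rank $r$, and this shows how to raise the eigenvalue in b).

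\subsection{Harmonic spinors}
The perturbation found in b) is Clifford multiplication by a differential form. To finish the proof, we show that every real form of degree $3$ modulo $4$ can be imitated by a $C^0$-small change of the metric (Theorem \ref{thm:approx}). For a constant three-form on a flat three-torus, the effect is visible in an example of Downes, Levitin and Vassiliev \cite{DLV}.

This approximation theorem has a second consequence. Hitchin \cite{Hi} showed that the dimension of $\ker D_g$ is unbounded on $S^3$. On an arbitrary closed spin manifold, a metric with $\ker D_g\ne0$ is known to exist for $n\equiv0,1,7 \pmod 8$ \cite{Hi}, for $n\equiv3\pmod4$ \cite{Ba1}, and for all $n\ge6$ \cite{CSS}. B\"ar conjectured that one exists whenever $n\ge3$. Dahl \cite{Da} prescribed finitely many simple nonzero eigenvalues. We prove the following.

\begin{theorem}\label{thm:harm}
Let $M$ be a closed connected spin manifold of dimension $n\ge3$. Then $\dim\ker D_g$ is unbounded as $g$ ranges over the Riemannian metrics on $M$.
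\end{theorem}

We know of no earlier proof of this statement, nor of the existence of one harmonic spinor on every $M$ in dimensions $4$ and $5$.

\medskip
Section \ref{sec:prelim} fixes notation and computes $\la_1(g_0)$. Section \ref{sec:approx} proves the approximation theorem, and Section \ref{sec:neg} deduces Theorem \ref{thm:main} b). The positivity estimate of Section \ref{sec:pos} is used in Section \ref{sec:ext} to prove Theorem \ref{thm:main} a). Section \ref{sec:harm} proves Theorem \ref{thm:harm}, and uses no representation theory.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spinors and potentials}
Let $Cl_n$ be the real Clifford algebra, with $c(X)^2=-|X|^2$. We work with the $Cl_n$-linear spinor bundle $S_g=P_{Spin}\times_{Spin(n)}Cl_n$ of \cite[II.7]{LM}. It is real and $\bZ_2$-graded, and $D_g$ is odd and commutes with the right action of $Cl_n$. The complexification of $S_g$ is a sum of $2^{\lceil n/2\rceil}$ copies of the usual spinor bundle, and on each copy $D_g$ is the usual operator up to sign. So it suffices to prove both theorems for $S_g$. We complexify whenever it is convenient.

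The $Cl_n$-linear endomorphisms of $S_g$ are the Clifford multiplications $c(H)$ by real forms $H$. Such an endomorphism is odd and symmetric precisely when
$$
H\in\Omega^3(M)\oplus\Omega^7(M)\oplus\Omega^{11}(M)\oplus\cdots .
$$
We call these forms {\bf potentials}, and write $D_{g,H}:=D_g+c(H)$.

Put $c_a=c(e_a)$ and $C_{abc}=g([e_a,e_b],e_c)$. In the trivialization given by the frame, the Koszul formula yields
\begin{equation}\label{eq:local}
D_g=\sum_a c_a\big(e_a+\tfrac12\operatorname{div}e_a\big)+\frac14\sum_{a<b<c}(C_{abc}+C_{bca}+C_{cab})\,c_ac_bc_c .
\end{equation}

\subsection{Cartan and PRV-components}
Let $G$ be as in Theorem \ref{thm:main}, with Lie algebra $\fg$. Denote the simple roots by $\al_i$, the fundamental weights by $\om_i$, and the longest Weyl group element by $w_0$. Let $V(\la)$ be the irreducible module of highest weight $\la$. Its Casimir eigenvalue is $C(\la)=\langle\la,\la+2\rho\rangle$. Set
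$$
h_i:=\langle\om_i,\rho\rangle,\qquad \om_I:=\sum_{i\in I}\om_i,\qquad E:=V(\om_1)\otimes\dots\otimes V(\om_r).
$$
Write $\la\preceq\mu$ if $\mu-\la$ is a sum of positive roots. On dominant weights, $C$ is strictly increasing for this order.

Let $\CS$ be a Hermitian module for the Clifford algebra of $\fg$, and let $e_a$ be an orthonormal basis of $\fg$. Then $\fg$ acts on $\CS$ by
$$
\pi_0(X)=\frac14\sum_{a,b}\langle[X,e_a],e_b\rangle c_ac_b,
$$
and $\CS$ is a multiple of $V(\rho)$; see \cite{Ko} and \cite[Lemma 2.2]{BP}. Suppose $\pi_1,\pi_2,\dots$ are unitary representations on further tensor factors. For $i,j\ge0$ define
$$
B_i:=\sum_ac_a\pi_i(e_a),\qquad \Omega_{ij}:=-\sum_a\pi_i(e_a)\pi_j(e_a).
$$
These operators are self-adjoint and commute with the diagonal action of $G$. For $i,j\ge1$ and $i\ne j$, the Clifford relations give
\begin{equation}\label{eq:B}
B_iB_j+B_jB_i=2\Omega_{ij},\qquad B_i^2=\Omega_{ii}-2\Omega_{0i}.
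\end{equation}

The highest weight of a constituent of $V(\la)\otimes V$ is the sum of $\la$ and a weight of $V$. This gives the following special case of the results of \cite{PRV}.

\begin{lemma}\label{lem:prv}
\begin{itemize}
\item[a)] Every constituent of $V(\la)\otimes V(\mu)$ has highest weight $\preceq\la+\mu$. The Cartan component $V(\la+\mu)$ occurs once. Hence $\Omega_{12}\le\langle\la,\mu\rangle$, with equality on the Cartan component.
\item[b)] Every constituent of $V(\rho)\otimes\bigotimes_{i\in I}V(\om_i)$ has highest weight $\succeq\rho+w_0\om_I$. Hence the Casimir operator of this module is at least $C(\rho-\om_I)$.
\end{itemize}
\end{lemma}

In b) we used that $\rho+w_0\om_I=-w_0(\rho-\om_I)$ is dominant.

\subsection{The first eigenvalue}\label{sec:first}
Trivialize the spinor bundle of $g_0$ by left translation, with fiber $\CS=Cl(\fg)\otimes\bC$. Then $\nabla_X=X+\frac12\pi_0(X)$. By the Peter--Weyl theorem,
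$$
L^2(G,\CS)=\bigoplus_{\la,\mu}V(\la)^*\otimes V(\mu)^*\otimes F_{\la\mu},\qquad
F_{\la\mu}:=\big(\CS\otimes V(\la)\otimes V(\mu)\big)^G .
$$
Let $\pi_1,\pi_2$ be the actions on $V(\la),V(\mu)$. The operator $D_{g_0}$ acts on $F_{\la\mu}$ by $B_1+\frac12B_0$. Since $B_0+B_1+B_2$ kills invariant vectors,
\begin{equation}\label{eq:DF}
D_{g_0}=\tfrac12(B_1-B_2)\quad\text{on }F_{\la\mu}.
\end{equation}
The diagonal Casimir operator $\sum_{i,j=0}^2\Omega_{ij}$ also vanishes there. With \eqref{eq:B}, this gives Parthasarathy's formula \cite{P} in the form
\begin{equation}\label{eq:parth}
4D_{g_0}^2=2C(\la)+2C(\mu)+3|\rho|^2\quad\text{on }F_{\la\mu}.
\end{equation}

A weight $\xi=\sum\ep_i\om_i$ lies in $\rho+2\Lambda$ when all $\ep_i$ are odd. If $\xi\in\Xi$, then $|\xi\pm2\al_i|\ge|\xi|$ forces $|\ep_i|\le2$. So every element of $\Xi$ has coordinates $\ep_i=\pm1$.

\begin{proposition}\label{prop:first}
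We have $4\la_1(g_0)=8|\rho|^2+m$. The value $\la_1(g_0)$ is attained exactly on the spaces $F_{\la\mu}$ with $\la=(\rho+\xi)/2$ and $\mu=(\rho-\xi)/2$ for some $\xi\in\Xi$.
\end{proposition}

\begin{proof}
The space $F_{\la\mu}$ is nonzero if and only if $V(\rho)$ occurs in $V(\la)\otimes V(\mu)$. In that case $\la+\mu=\rho+\beta$ with $\beta\succeq0$, and \eqref{eq:parth} becomes
$$
4D_{g_0}^2=8|\rho|^2+6\langle\rho,\beta\rangle+\tfrac12|2\la-\rho|^2+\tfrac12|2\mu-\rho|^2 .
$$
This is at least $8|\rho|^2+m$, with equality exactly when $\beta=0$ and $2\la-\rho\in\Xi$. Conversely, for $\xi\in\Xi$ the weights $(\rho\pm\xi)/2$ are dominant, and $V(\rho)$ is their Cartan component.
\end{proof}

\section{Approximation of Potentials by Metrics}\label{sec:approx}

\begin{theorem}\label{thm:approx}
Let $(M,g)$ be a closed spin manifold. Let $H_y$ be a smooth family of potentials, parametrized by a closed Euclidean ball $\bB$, and let $\delta>0$. Then there are smooth families of metrics $g_y$ and of even $Cl_n$-linear isometries $U_y:S_g\to S_{g_y}$ with the following properties. Each $g_y$ has the same volume form as $g$, satisfies $e^{-\delta}g\le g_y\le e^{\delta}g$, and
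$$
\big\|U_y^{-1}(D_{g_y}+i)^{-1}U_y-(D_{g,H_y}+i)^{-1}\big\|_{L^2\to L^2}<\delta\qquad(y\in\bB).
$$
\end{theorem}

\subsection{General Strategy}
We let $g$ also depend smoothly on $y$, and remove the potential one term at a time. All estimates are uniform in $y$, which we drop from the notation.

By a partition of unity, $H$ is a finite sum of terms $f\,dx^{i_1}\wedge\dots\wedge dx^{i_p}$, with $f$ compactly supported in a coordinate ball. Fix a term of the largest degree $p$, and let $H_0$ be the sum of the others. Put $\phi=x^{i_1}$. The Gram--Schmidt process gives an oriented orthonormal coframe with $e^1=d\phi/|d\phi|$ in which, after renaming $f$,
$$
H=H_0+f\,e^1\wedge\dots\wedge e^p .
$$
Choose a function $v$, compactly supported in the ball and equal to $1$ on the support of $f$. For small $\eta>0$ put $t=\phi/\eta^2$. Given endomorphisms $X,Y$ and a function $u$, set
\begin{equation}\label{eq:Z}
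Z=u\cos t\,X+v\sin t\,Y,\qquad\text{so that}\qquad[Z,\dot Z]=uv\,[X,Y].
\end{equation}
Here the dot is the derivative in $t$. Producing a bracket by fast oscillation is a familiar device in control theory. Note that $e_1t=|d\phi|/\eta^2$, while $e_at=0$ for $a>1$.

We write $O(\eta)$ for a tensor, or a differential operator of order at most one, whose coefficients are uniformly of size $\eta$. We will construct a pair $(g',H')$ with $g'=g+O(\eta)$ and the same volume form, an isometric identification of the spinor bundles, and a bundle map $A=1+O(\eta)$, such that
\begin{equation}\label{eq:step}
D_{g',H'}\,A=D_{g,H}+O(\eta).
\end{equation}
For $p=3$ we will have $H'=H_0$. For $p>3$, the form $H'-H_0$ will be a potential of degree less than $p$.

This suffices. Indeed, put $R=(D_{g,H}+i)^{-1}$ and $R'=(D_{g',H'}+i)^{-1}$. By \eqref{eq:step},
$$
AR-R'=R'\circ O(\eta)\circ R .
$$
Now $\|R'\|\le1$, and $R:L^2\to H^1$ is bounded independently of $\eta$. Hence $\|R-R'\|=O(\eta)$. The potential disappears after finitely many steps, and at each step we take $\eta$ as small as we please.

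\subsection{Degree three}
Take $u=2f/|d\phi|$. Let $X,Y$ be the symmetric endomorphisms of $TM$ that kill $e_a$ for $a\ne2,3$ and satisfy
$$
Xe_2=e_2,\quad Xe_3=-e_3,\quad Ye_2=e_3,\quad Ye_3=e_2 .
$$
Put $b=\exp(\eta Z)$, and let $g'$ be the metric with orthonormal frame $e'_a=be_a$. Since $\det b=1$, the volume form is unchanged. As in \cite{BG}, the map $b$ identifies the spinor bundles. In the frames $e_a$ and $e_a'$ the identification is the identity.

We compare the two sides of \eqref{eq:local}. Only $e_2$ and $e_3$ are changed, and they move within their own span, along which $t$ is constant. Therefore $e_a'=e_a+O(\eta)$ and $\operatorname{div}e_a'=\operatorname{div}e_a+O(\eta)$. For the same reason the structure functions change by $O(\eta)$, except that for $j,k\in\{2,3\}$,
$$
C'_{1jk}=-C'_{j1k}=C_{1jk}+\eta^{-2}|d\phi|\,g(b^{-1}\dot b\,e_j,e_k)+O(\eta).
$$
By \eqref{eq:Z},
$$
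b^{-1}\dot b=\eta\dot Z-\tfrac12\eta^2uv[X,Y]+O(\eta^3).
$$
The first term is symmetric, so it cancels in the cyclic sum. Also $[X,Y]e_2=-2e_3$ and $[X,Y]e_3=2e_2$. Thus $C_{123}+C_{231}+C_{312}$ increases by $2uv|d\phi|+O(\eta)=4f+O(\eta)$, and
$$
D_{g'}=D_g+f\,c_1c_2c_3+O(\eta).
$$
Clifford multiplication by $H_0$ changes by $O(\eta)$. So \eqref{eq:step} holds with $A=1$ and $H'=H_0$.

\subsection{Higher degree}
Now let $p\ge7$. Take $g'=g$, $u=f/|d\phi|$, and
$$
X=c_1\cdot c_2c_3c_4,\qquad Y=c_1\cdot c_5\cdots c_p .
$$
The elements $c_1$, $c_2c_3c_4$ and $c_5\cdots c_p$ anticommute in pairs, so $[X,Y]=2c_2\cdots c_p$. Put
$$
A=1+\eta Z+\tfrac12\eta^2Z^2,\qquad V=-\eta^{-1}|d\phi|\,c_1\dot Z .
$$
Then $V$ is Clifford multiplication by the sum of a three-form and a $(p-4)$-form. Let $H'$ be $H_0$ plus these two forms. We have
\begin{align*}
D_gA&=D_g+|d\phi|\,c_1\big(\eta^{-1}\dot Z+\tfrac12(Z\dot Z+\dot ZZ)\big)+O(\eta),\\
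VA&=-|d\phi|\,c_1\big(\eta^{-1}\dot Z+\dot ZZ\big)+O(\eta).
\end{align*}
The sum is
$$
D_g+\tfrac12|d\phi|\,c_1[Z,\dot Z]+O(\eta)=D_g+f\,c_1\cdots c_p+O(\eta).
$$
This is \eqref{eq:step}, and Theorem \ref{thm:approx} follows. \qed

\section{Proof of Theorem \ref{thm:main} -- The Non-extremal Types}\label{sec:neg}

\subsection{A Clifford algebra on the lowest eigenspinors}
Let $\CS=Cl(\fg)\otimes\bC$, and let $\pi_1,\dots,\pi_r$ be the actions on the factors of $E$. Put $F=(\CS\otimes E)^G$. Since $V(\rho)$ occurs once in $E$, as the Cartan component, the space $(V(\rho)\otimes E)^G$ is a line. It is the PRV-component of $V(\rho)\otimes V(\rho)$.

Let $\xi=\sum\ep_i\om_i\in\Xi$ and $I=\{i:\ep_i=1\}$. The weights attached to $\xi$ in Proposition \ref{prop:first} are $\la=\om_I$ and $\mu=\om_{I^c}$. Embed $V(\la)$ and $V(\mu)$ as Cartan components of the corresponding partial tensor products. By multiplicity one, this identifies $F_{\la\mu}$ with $F$. Then \eqref{eq:DF} reads
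\begin{equation}\label{eq:Dxi}
D_{g_0}=\tfrac12\sum_i\ep_iB_i\quad\text{on }F_{\la\mu}\cong F .
\end{equation}

On $F$ we have $\Omega_{ij}=\langle\om_i,\om_j\rangle$ for distinct $i,j\ge1$, and $\Omega_{ii}=|\om_i|^2+2h_i$. Invariance gives $\Omega_{0i}=-\sum_{j\ge1}\Omega_{ij}=-3h_i$. So by \eqref{eq:B}, for every $x=\sum x_i\om_i$ with $x_i\in\bR$,
\begin{equation}\label{eq:Q}
\Big(\sum_ix_iB_i\Big)^2=Q(x):=|x|^2+8\sum_ih_ix_i^2\quad\text{on }F .
\end{equation}

\begin{lemma}\label{lem:real}
If $-w_0x=x$, there is a bi-invariant potential $H$ on $G$ such that $c(H)=\sum x_iB_i$ on $F$.
\end{lemma}

\begin{proof}
The module $\CS$ is a multiple of $V(\rho)$, and $(V(\rho)\otimes E)^G$ is a line. Hence $q\mapsto(q\otimes1)|_F$ is a $*$-isomorphism $\End_G(\CS)\to\End(F)$. Let $q$ correspond to $\sum x_iB_i$. Then $q$ is self-adjoint and odd, and commutes with right multiplications. So $q$ is left multiplication by an element of $Cl(\fg)\otimes\bC$. This element commutes with $\pi_0(\fg)$, so it is invariant under the adjoint action.

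It remains to check that $q$ is real. Define $i^*$ by $\om_{i^*}=-w_0\om_i$. The complex conjugate of $V(\om_i)$ is $V(\om_{i^*})$. So there is an antilinear automorphism of $E$ that carries $\pi_i$ to $\pi_{i^*}$ for all $i$. Its tensor product with the conjugation of $\CS$ preserves $F$, and carries $B_i$ to $B_{i^*}$ and $q$ to $\bar q$. Since $x_{i^*}=x_i$, we get $\bar q=q$.
\end{proof}

\begin{proposition}\label{prop:crit}
Suppose the span of $\Xi$ does not contain the fixed space of $-w_0$. Then the conclusion of Theorem \ref{thm:main} b) holds.
\end{proposition}

\begin{proof}
Both $\Xi$ and $Q$ are preserved by $-w_0$. So there is $x\ne0$, fixed by $-w_0$, that is $Q$-orthogonal to $\Xi$. Let $H$ be given by Lemma \ref{lem:real}. The operator $c(H)$ preserves each $F_{\la\mu}$. On the space attached to $\xi\in\Xi$, \eqref{eq:Dxi} and \eqref{eq:Q} give
$$
D_{g_0,\tau H}^2=Q(\xi/2+\tau x)=\la_1(g_0)+\tau^2Q(x)\qquad(\tau\in\bR).
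$$
On the remaining spaces $D_{g_0}^2$ is bounded below by a number larger than $\la_1(g_0)$. So for a small $\tau\ne0$ there is $c>0$ with $D_{g_0,\tau H}^2\ge\la_1(g_0)+2c$.

For a self-adjoint operator $D$ we have $\|(D+i)^{-1}\|^{-2}=1+\min\operatorname{spec}D^2$. Apply Theorem \ref{thm:approx} to $\tau H$ to get a metric $g'$, and put $g=e^\delta g'$. Then $g_0\le g\le e^{2\delta}g_0$. For all small $\delta$ we have $\la_1(g)=e^{-\delta}\la_1(g')\ge\la_1(g_0)+c$.
\end{proof}

\subsection{The set $\Xi$}\label{sec:Xi}
We verify the hypothesis of Proposition \ref{prop:crit}, using the standard coordinates $\xi=(z_1,z_2,\dots)$ and Bourbaki's numbering. Recall that $\rho+2\Lambda$ consists of the vectors whose pairing with every simple coroot is odd. In the classical types, all differences $z_j-z_{j+1}$ are therefore odd integers.

\smallskip
\textbf{Type $\mathbf{A_r}$, $r\ge2$:} Here $(r+1)|\xi|^2=\sum_{j<k}(z_j-z_k)^2$, and $z_j-z_k\equiv j-k\pmod 2$. So $\Xi=\{\pm(\om_1-\om_2+\om_3-\cdots)\}$. The fixed space of $-w_0$ has dimension $\lceil r/2\rceil$. This is at least two unless $r=2$. For $r=2$ the fixed space is $\bR\rho$, which is not the span of $\Xi$.

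\textbf{Type $\mathbf{B_r}$, $r\ge2$:} All $z_j$ lie in $\frac12+\bZ$. So $\Xi=\{\pm\frac12(1,-1,1,\dots)\}$, while $-w_0=1$.

\textbf{Type $\mathbf{C_r}$, $r\ge2$:} The coordinate $z_r$ is odd. So $\Xi$ is given by $z_j=\pm1$ for $j\equiv r\pmod2$, and $z_j=0$ otherwise. Its span has dimension $\lceil r/2\rceil<r$, while $-w_0=1$.

\textbf{Type $\mathbf{D_r}$:} The $z_j$ are integers of alternating parity. For odd $r$, the set $\Xi$ is given by $z_j=\pm1$ for even $j$, and $z_j=0$ otherwise. Its span has dimension $(r-1)/2$, while the fixed space has dimension $r-1$. For even $r$ both parity patterns contribute, and $m=r/2$. We return to this case in Section \ref{sec:ext}.

\textbf{Types $\mathbf{G_2}$, $\mathbf{F_4}$, $\mathbf{E_6}$:} Let $m_\Lambda$ be the least square length of a nonzero weight. If $\xi,\xi'\in\Xi$ and $\xi'\ne\pm\xi$, then $(\xi\pm\xi')/2$ are nonzero weights whose square lengths add up to $m$. So $\Xi$ spans a line as soon as $m<2m_\Lambda$. The coset $\rho+2\Lambda$ contains the roots
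$$
\al_1+\al_2\ \ (G_2),\qquad \tfrac12(-1,1,-1,1)\ \ (F_4),\qquad \al_2+\al_3+\al_4+\al_5\ \ (E_6).
$$
The first two have square length $m_\Lambda$, and the third has square length $\frac32m_\Lambda$. The fixed spaces of $-w_0$ have dimensions $2$, $4$ and $4$.

\smallskip
This proves Theorem \ref{thm:main} b). \qed

\begin{example}
Let $G=SU(3)$, with roots of square length $2$. Then $\Xi=\{\pm(\om_1-\om_2)\}$ and $\la_1(g_0)=25/6$. We may take $x=\rho$, so that $\sum x_iB_i=-B_0$ on $F$. Thus $H$ is a multiple of the Cartan three-form. For small $\tau$, the first eigenvalue of $D_{g_0,\tau H}^2$ is $25/6+18\tau^2$.
\end{example}

\section{A Positivity Estimate}\label{sec:pos}

Let $\ep=(\ep_1,\dots,\ep_r)$ be a random vector of signs, with mean $s\in[-1,1]^r$. Put
$$
\xi=\sum_i\ep_i\om_i,\qquad\bar\xi=\sum_is_i\om_i,\qquad\Var(\xi)=\bE|\xi|^2-|\bar\xi|^2 .
$$

\begin{proposition}\label{prop:pos}
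For every Hermitian Clifford module $\CS$, we have on $\CS\otimes E$
$$
\bE\Big(\sum_i(\ep_i-s_i)B_i\Big)^2\le\Var(\xi)+8\sum_ih_i(1-s_i^2).
$$
\end{proposition}

\begin{proof}
Let $\Sigma_{ij}$ be the covariance matrix of $\ep$, and put $a_i=\Sigma_{ii}=1-s_i^2$. The conditional mean of $\ep_j$ given $\ep_i$ is an affine function of $\ep_i$, with slope in $[-1,1]$. Hence
\begin{equation}\label{eq:cov}
|\Sigma_{ij}|\le\min(a_i,a_j).
\end{equation}
For distinct $i,j\ge1$ put $N_{ij}=\langle\om_i,\om_j\rangle-\Omega_{ij}$. By Lemma \ref{lem:prv} a), $N_{ij}\ge0$. By \eqref{eq:B}, the left side of the proposition is
\begin{equation}\label{eq:lhs}
\Var(\xi)+2\sum_ia_ih_i-2\sum_ia_i\Omega_{0i}-\sum_{i\ne j}\Sigma_{ij}N_{ij}.
\end{equation}

For a subset $I$ of $\{1,\dots,r\}$, Lemma \ref{lem:prv} b) says
$$
C(\rho)+2\sum_{i\in I}\Omega_{0i}+\sum_{i,j\in I}\Omega_{ij}\ge C(\rho-\om_I).
$$
Since $C(\rho)-C(\rho-\om_I)=4\langle\rho,\om_I\rangle-|\om_I|^2$, this is equivalent to
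$$
-2\sum_{i\in I}\Omega_{0i}\le6\sum_{i\in I}h_i-\sum_{i,j\in I,\ i\ne j}N_{ij}.
$$
Take $I=\{i:a_i>\tau\}$ and integrate over $\tau\in[0,1]$. The result is
$$
-2\sum_ia_i\Omega_{0i}\le6\sum_ia_ih_i-\sum_{i\ne j}\min(a_i,a_j)N_{ij}.
$$
Substitute this in \eqref{eq:lhs}. By \eqref{eq:cov}, each $N_{ij}$ then has a nonpositive coefficient, and can be dropped.
\end{proof}

\section{Proof of Theorem \ref{thm:main} -- Types $A_1$, $D_{2k}$, $E_7$, $E_8$}\label{sec:ext}

\subsection{A family of twisted operators}
We follow Vafa and Witten, but use $r$ parameters. For related uses of families in scalar curvature comparison, see \cite{LZ, FSS}. Let $\theta$ be the left Maurer--Cartan form. For $s\in[-1,1]^r$, define a unitary connection on $G\times E$ by
$$
\nabla^s=d+\sum_i\frac{1+s_i}{2}\,\pi_i(\theta).
$$
Let $D_g^s$ be the Dirac operator of $g$ twisted by $\nabla^s$. The gauge transformation $\pi_i:G\to U(E)$ identifies the connections with $s_i=1$ and $s_i=-1$. In particular, for $\ep\in\{\pm1\}^r$ the operator $D_g^\ep$ is unitarily equivalent to $D_g\otimes1$.

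\begin{lemma}\label{lem:index}
For every metric $g$ on $G$, there is $s\in[-1,1]^r$ with $\ker D_g^s\ne0$.
\end{lemma}

\begin{proof}
Reparametrize each $s_i$ so that it is constant near the ends of the interval, and glue opposite faces of the cube by the $\pi_i$. We get a Hermitian bundle with connection on $G\times T^r$. It is a tensor product of $r$ clutching bundles. The $i$th of these has Chern character
$$
\dim V(\om_i)\pm dt_i\wedge\ch\beta_i,
$$
where $\beta_i\in K^{-1}(G)$ is the class of the $i$th fundamental representation. By Hodgkin's theorem \cite{Ho}, $K^*(G)$ is the exterior algebra on $\beta_1,\dots,\beta_r$. So $\prod\ch\beta_i$ is a nonzero class of top degree. The manifold $G\times T^r$ is parallelizable and has even dimension. By the Atiyah--Singer theorem, its twisted Dirac operator has nonzero index.

For the metric $g+\eta^{-2}dt^2$, write this operator as $\mathcal D_G+\eta\mathcal D_T$. The anticommutator of $\mathcal D_G$ and $\mathcal D_T$ has order zero. Thus
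$$
\|(\mathcal D_G+\eta\mathcal D_T)\psi\|^2\ge\|\mathcal D_G\psi\|^2-O(\eta)\|\psi\|^2 .
$$
If all $D_g^s$ were invertible, compactness of the cube would make the right side positive for small $\eta$. This contradicts the nonvanishing of the index.
\end{proof}

\begin{proposition}\label{prop:reduce}
Suppose that for each $s\in[-1,1]^r$ there is a random vector of signs with mean $s$ such that
\begin{equation}\label{eq:var}
\Var(\xi)\le m+8\sum_ih_is_i^2 .
\end{equation}
Then $g_0$ is Dirac extremal.
\end{proposition}

\begin{proof}
Let $g\ge g_0$. Choose $s$ and $\psi\ne0$ with $D_g^s\psi=0$, and take $\ep$ as in the hypothesis. At a point of $G$, let $e_a$ be a $g_0$-orthonormal basis that is $g$-orthogonal. Put $\nu_a=|e_a|_g^{-1}\in(0,1]$, and let $c_a$ be Clifford multiplication by the $g$-unit vector $\nu_ae_a$. At this point,
$$
2D_g^\ep\psi=2(D_g^\ep-D_g^s)\psi=\sum_i(\ep_i-s_i)\sum_a\nu_ac_a\pi_i(e_a)\psi .
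$$
The expected square norm of the right side is a convex function of $\nu\in[-1,1]^{\dim G}$. At a vertex of this cube, the operators $\nu_ac_a$ satisfy the Clifford relations, so Proposition \ref{prop:pos} applies. Its bound therefore holds for all $\nu$. Integrate over $G$, and use $\sum h_i=|\rho|^2$ and \eqref{eq:var}. We obtain
$$
4\la_1(g)\|\psi\|^2\le4\,\bE\|D_g^\ep\psi\|^2\le(m+8|\rho|^2)\|\psi\|^2 .
$$
The claim follows from Proposition \ref{prop:first}.
\end{proof}

It remains to verify \eqref{eq:var}. In type $A_1$ it is clear, since $\Var(\xi)=(1-s^2)m$. In the other cases we normalize the roots to have square length $2$.

\subsection{Type $D_r$, $r$ even}
Recall that $m=r/2$. Write $\bar\xi=(\bar z_1,\dots,\bar z_r)$. Then $s_j=\bar z_j-\bar z_{j+1}$ for $j<r$, and $s_r=\bar z_{r-1}+\bar z_r$. There are two cases.

\smallskip
\noindent(a) Suppose $|\bar z_{r-1}|\le\frac12$ and $|\bar z_r|\le\frac12$. Choose $u\in(-\frac12,\frac12)$ and $p\in\{0,1\}$ uniformly and independently. Let $z_j$ be the one of the two integers
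$$
\lfloor\bar z_j+u\rfloor,\qquad\lfloor\bar z_j+u\rfloor+1
$$
that is congruent to $j+p$ modulo $2$. The difference $z_j-z_{j+1}$ is odd and has absolute value at most $2$, so it is $\pm1$. Also $z_{r-1},z_r\in\{0,\pm1\}$, so $z_{r-1}+z_r=\pm1$. Thus $\xi=(z_j)$ comes from a vector of signs. The variable $z_j$ has mean $\bar z_j$, and its variance is $\frac14+\Var\lfloor\bar z_j+u\rfloor\le\frac12$. Hence $\Var(\xi)\le m$.

\smallskip
\noindent(b) Otherwise $\max(|s_{r-1}|,|s_r|)>\frac12$. Since $h_{r-1}=h_r=r(r-1)/4$, we have $8\sum h_is_i^2>r(r-1)/2$. Choose the signs independently. Then
$$
\Var(\xi)\le\sum_i|\om_i|^2=\frac r2+\frac{(r-1)(r-2)}2,
$$
and \eqref{eq:var} holds.

\subsection{Types $E_7$ and $E_8$}
The roots of even height form the root system of a maximal compact subalgebra of the split real form. Its type is $A_7$ or $D_8$, respectively. Reflections in these roots preserve $\rho+2\Lambda$, hence $\Xi$, and they act irreducibly. So the uniform distribution $\xi^0=\sum\ep_i^0\om_i$ on $\Xi$ has mean zero and scalar covariance. Since $\langle\xi^0,\al_i\rangle=\pm1$, the scalar is $\frac12$. Thus
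\begin{equation}\label{eq:iso}
\bE\langle\xi^0,x\rangle^2=\tfrac12|x|^2,\qquad m=r/2,\qquad\bE\,\ep_i^0\ep_j^0=\tfrac12\langle\al_i,\al_j\rangle .
\end{equation}
As $\Xi=-\Xi$, the first identity shows that the convex hull of $\Xi$ contains the ball $|x|^2\le\frac12$.

Put $k_i=2|\om_i|^2-1$. The values are as follows.
$$
\begin{array}{c|l|l}
 & (k_i) & (2h_i)\\ \hline
E_7 & 3,6,11,23,14,7,2 & 34,49,66,96,75,52,27\\
E_8 & 7,15,27,59,39,23,11,3 & 92,136,182,270,220,168,114,58
\end{array}
$$
In both cases $k_i\le h_i/2$, $\sum k_i\le184$ and $h_i>2$. Define $t\ge0$ by $t^2=8\sum h_is_i^2$. We must arrange that $\Var(\xi)\le m+t^2$.

\smallskip
\noindent(a) Suppose $t\le2$. Since $\langle\om_i,\om_j\rangle\ge0$, we have $|\bar\xi|^2\le\sum h_is_i^2\le\frac12$. So $\bar\xi$ is the mean of a distribution on $\Xi$, and then $\bE|\xi|^2=m$.

\smallskip
\noindent(b) Suppose $t\ge4$. Start with $\ep^0$, and independently replace each $\ep_i^0$ by the sign of $s_i$ with probability $|s_i|$. The mean is $s$. For $i\ne j$, \eqref{eq:iso} gives
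$$
\Sigma_{ij}=\tfrac12(1-|s_i|)(1-|s_j|)\langle\al_i,\al_j\rangle\le\tfrac12(1-|s_i|-|s_j|)\langle\al_i,\al_j\rangle .
$$
Moreover $\sum_{j\ne i}\langle\al_i,\al_j\rangle\langle\om_i,\om_j\rangle=-k_i$. Therefore
$$
\Var(\xi)\le\sum_i|\om_i|^2-\tfrac12\sum_i(1-2|s_i|)k_i=m+\sum_ik_i|s_i| .
$$
By the Cauchy--Schwarz inequality, the last sum is at most $\sqrt{184/16}\;t\le t^2$.

\smallskip
\noindent(c) Suppose $2<t<4$. The points $2s/t$ and $4s/t$ lie in the cube, because $h_i>2$. They fall under (a) and (b) respectively. Mix the two distributions, giving weight $w=(t-2)/2$ to the second. The mean is $s$, and
$$
\bE|\xi|^2\le m+\frac{16w}{t^2}\big(t^2+|\bar\xi|^2\big).
$$
Since $16w=8(t-2)\le t^2$, we get $\Var(\xi)\le m+t^2$.

\smallskip
This proves Theorem \ref{thm:main} a). \qed

\begin{remark}
We do not determine the case of equality in Theorem \ref{thm:main} a), nor the supremum of $\la_1(g)$ over $g\ge g_0$ in the types of b).
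\end{remark}

\section{Proof of Theorem \ref{thm:harm}}\label{sec:harm}

We build a potential on a cylinder whose kernel is large, and stable in the sense of Colin de Verdi\`ere \cite{CdV}. We then insert the cylinder in $M$, and replace the potential by a metric.

\subsection{The cylinder}
A coordinate ball of $M$ contains a hypersurface $\bT$ diffeomorphic to $T^{n-1}$, namely the boundary of a tubular neighborhood of a standard $T^{n-2}$. Its spin structure is nontrivial, because the meridian bounds a disc. After a change of basis, spinors on $\bT$ are antiperiodic in the first direction and periodic in the others.

Give $\bT=T^2\times T^{n-3}$ a flat product metric. The Fourier modes of spinors are then the pairs $(k,k'')$, where $k''$ ranges over a lattice in $\bR^{n-3}$ and
$$
k\in L=(\bZ+\tfrac12)f_1+\bZ f_2\subset\bR^2 .
$$
Choose the metric so that $|f_1|^2$, $\langle f_1,f_2\rangle$ and $|f_2|^2$ are linearly independent over $\mathbb Q$. Then $|k|=|k'|$ in $L$ only when $k'=\pm k$.

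Fix $N$. Choose pairwise non-collinear $k_1,\dots,k_N\in L$ with $|k_{j+1}|>2|k_j|$. On the cylinder $\bR\times\bT$, with coordinates $x_1,\dots,x_n$, consider
$$
A=D+v(x_1)\,c_1c_2c_3,\qquad v\in C_c^\infty(\bR),
$$
and let $K$ be its $L^2$-kernel.

\begin{lemma}\label{lem:ode}
One can choose $v$ so that the Fourier modes occurring in $K$ are exactly $(\pm k_j,0)$, $1\le j\le N$.
\end{lemma}

\begin{proof}
The term $ic(k'')$ anticommutes with the rest of $A$, so only $k''=0$ can contribute. Put $\kappa=|k|$, $\sigma=ic_1c(k)/\kappa$ and $J=-c_2c_3$. Then $\sigma^2=1$, $J^2=-1$ and $\sigma J=-J\sigma$. The equation for the mode $(k,0)$ is $\psi'=(\kappa\sigma+vJ)\psi$. It is a sum of copies of the real system
$$
w_1'=\kappa w_1-vw_2,\qquad w_2'=vw_1-\kappa w_2 .
$$
Take the solution equal to $(e^{\kappa x_1},0)$ near $-\infty$. Its argument $\vartheta_\kappa$ satisfies $\vartheta_\kappa'=v-\kappa\sin2\vartheta_\kappa$. The mode occurs if and only if $\vartheta_\kappa(b)\equiv\pi/2\pmod\pi$, for $b$ to the right of the support of $v$. This is impossible when $\kappa>\max|v|$, since $|\vartheta_\kappa|$ then stays below $\pi/4$.

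The derivative of $\vartheta_\kappa(b)$ in a direction $\dot v$, supported to the left of the support of $v$, is a positive multiple of $\int\dot v\,e^{2\kappa x_1}dx_1$. These functionals are independent for distinct $\kappa$. So for any finite set of values of $\kappa$, the map $v\mapsto(\vartheta_\kappa(b))_\kappa$ is a submersion.

Next we use a standard controllability argument; compare \cite{JS}. For $\kappa=|k_1|,\dots,|k_N|$, consider the transfer matrices of all smooth potentials compactly supported in some interval. Their closure in $SL(2,\bR)^N$ is a semigroup. It contains $(\exp\tau(\kappa\sigma+vJ))_\kappa$ for all $\tau\ge0$ and all constants $v$. For large $v$ these one-parameter groups are bounded, so it contains them for $\tau<0$ as well. Now $(\kappa\sigma)_\kappa$ and $(J)_\kappa$ generate $\mathfrak{sl}(2,\bR)^N$, because $\operatorname{ad}(\kappa\sigma)^{2l}J=(2\kappa)^{2l}J$ and the $\kappa$ are distinct. Hence the transfer matrices are dense in $SL(2,\bR)^N$.

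By the submersion property, potentials supported in $(-1,0)$ produce a nonempty open set of $N$-tuples of angles at $x_1=0$. By density, some potential supported in $(0,b)$ carries one of these tuples to $(\pi/2,\dots,\pi/2)$ modulo $\pi$. So all the required modes occur. Only finitely many $k\in L$ have $|k|\le\max|v|+1$. A small perturbation of $v$, again by the submersion property, removes the unwanted ones and keeps the others.
\end{proof}

Fix such a $v$, so that $\dim K\ge2N$. Let $P$ be the orthogonal projection onto $K$. Let $\mathcal T$ be the space of odd symmetric $Cl_n$-linear endomorphisms of $K$.

\begin{lemma}\label{lem:sap}
Every element of $\mathcal T$ equals $P\,c(H)|_K$ for some compactly supported potential $H$.
\end{lemma}

\begin{proof}
We first show that the operators $PW|_K$ span $\End(K)$, where $W$ ranges over all compactly supported bundle endomorphisms. An element orthogonal to all of them has an integral kernel $T\in K\otimes K$ with $T(x,x)=0$ for all $x$.

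To the right of the support of $v$, the elements of $K\otimes\bC$ are sums of terms $e^{\zeta\cdot x}u$, where
$$
\zeta=(-|k|,ik,0),\qquad k=\pm k_j,\qquad u\in\ker c(\zeta).
$$
They are determined by their restriction to this region. By the choice of the $k_j$, the sum $\zeta+\zeta'$ determines the unordered pair $\{\zeta,\zeta'\}$. So the components $T_{\zeta\zeta'}\in\ker c(\zeta)\otimes\ker c(\zeta')$ of $T$ satisfy $T_{\zeta\zeta'}+T_{\zeta'\zeta}=0$. For $\zeta\ne\zeta'$ we have $\zeta\cdot\zeta'=|k||k'|-\langle k,k'\rangle\ne0$, so $\ker c(\zeta)\cap\ker c(\zeta')=0$. It follows that $T=0$.

Now let $PW|_K\in\mathcal T$. Average $W$ over the finite group generated by the right Clifford generators, and take its odd symmetric part. This does not change $PW|_K$, and the result is Clifford multiplication by a potential.
\end{proof}

Choose a linear map $y\mapsto H_y$ from $\mathcal T$ to compactly supported potentials, with $Pc(H_y)|_K=y$.

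\subsection{Gluing}
Fix a metric on $M$ that is the flat product near $\bT$. Let $M_R$ be $M$ with this collar stretched to $[-R,R]\times\bT$. For large $R$, the operator $A$ on the collar extends by the Dirac operator to an operator $A_R$ on $M_R$. Let $M_\infty$ be obtained by cutting $M$ along $\bT$ and attaching two half-infinite cylinders. Let $K_\infty$ be the $L^2$-kernel of its Dirac operator.

The Dirac operator of $\bT$ is invertible. So both $A$ and the Dirac operator of $M_\infty$ are Fredholm \cite{Me}. Choose $c>0$ such that $0$ is the only possible point of either spectrum in $[-2c,2c]$. Note that $d:=\dim K_\infty$ does not depend on $N$.

Choose functions with $\chi_1^2+\chi_2^2=1$ and $|d\chi_j|=O(1/R)$. We require that $\chi_1$ be supported in the collar and equal $1$ on $[-R/3,R/3]\times\bT$. Then
$$
\|A_R\chi_1\psi\|^2+\|A_R\chi_2\psi\|^2=\|A_R\psi\|^2+O(R^{-2})\|\psi\|^2 .
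$$
So for large $R$ we have $\|A_R\psi\|\ge c\|\psi\|$ whenever $\chi_1\psi\perp K$ and $\chi_2\psi\perp K_\infty$. On the other hand, multiplication by $\chi_1$ and $\chi_2$ embeds $K\oplus K_\infty$ almost isometrically in $L^2(M_R)$, and $A_R$ has norm $o(1)$ on the image. By the min-max principle, $A_R$ has exactly $\dim K+d$ eigenvalues in $(-c,c)$, and they tend to $0$ as $R\to\infty$.

\subsection{Conclusion}
Let $\bB\subset\mathcal T$ be the ball of radius $\eta$. We choose $\eta$ small, then $R$ large, and then $\delta$ small. For $y\in\bB$ put $A_y=A_R+c(H_y)$. This operator has no eigenvalue of absolute value in $[c/4,3c/4]$. Its spectral projection $\Pi_y'$ for the interval $(-c/2,c/2)$ has rank $\dim K+d$.

Let $\iota:K\to L^2(M_R)$ be multiplication by $\chi_1$. Then
$$
\iota^*A_y\iota=y+o(1),\qquad\|A_y\iota\|=O(\eta)+o(1),\qquad\|(1-\Pi_y')\iota\|\le\tfrac2c\|A_y\iota\| ,
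$$
where the constant in $O(\eta)$ is independent of $R$. Therefore
\begin{equation}\label{eq:eff}
\iota^*A_y\Pi_y'\iota=y+O(\eta^2)+o(1).
\end{equation}

Apply Theorem \ref{thm:approx} to the family $A_y$, and put $D_y=U_y^{-1}D_{g_y}U_y$. For any continuous compactly supported function $\varphi$, the norm of $\varphi(D_y)-\varphi(A_y)$ tends to $0$ with $\delta$, uniformly in $y$. This holds because $\varphi$ is a uniform limit of polynomials in $(x\pm i)^{-1}$. Let $\Pi_y$ be the spectral projection of $D_y$ for $(-c/2,c/2)$. For small $\delta$, it is continuous in $y$ and has rank $\dim K+d$. Moreover $\Pi_y\iota$ is injective, and \eqref{eq:eff} also holds for
$$
q(y):=\iota^*D_y\Pi_y\iota\in\mathcal T .
$$
With our choices of $\eta$, $R$ and $\delta$, the map $y\mapsto y-q(y)$ sends $\bB$ into itself. By Brouwer's theorem, $q(y)=0$ for some $y\in\bB$.

For this $y$, the bilinear form of $D_y$ on the image of $\Pi_y$ vanishes on the subspace $\Pi_y\iota K$, which has codimension $d$. Hence its radical has dimension at least $\dim K-d$. That is,
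$$
\dim\ker D_{g_y}\ge2N-d .
$$
Since $M_R$ is diffeomorphic to $M$ and $N$ is arbitrary, Theorem \ref{thm:harm} follows. \qed

\end{document}
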